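\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}

\title[Von Neumann's inequality for column multipliers]
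{Column multipliers of complete Pick spaces satisfy von Neumann's inequality on the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Hartz proved that on a complete Pick space, the transpose of a contractive column multiplier
  is a contractive row multiplier. We show that the transpose can be replaced by any
  operator-valued holomorphic function that is bounded by $1$ on the Euclidean unit ball.
  Equivalently, a finite tuple of multiplication operators is a column contraction if and only if
  it dilates to a spherical unitary. The column-row and column-matrix properties are two linear
  instances of this result, and we obtain a new proof of both.
  We also show that the space on $\bB_7$ with kernel $(1-\langle z,w\rangle)^{-3}$ fails the
  column-row property with constant $1$, which answers the constant $1$ version of a question of Hartz.
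\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}

Let $T=(T_1,\ldots,T_N)$ be a tuple of commuting operators on a Hilbert space. There are several ways
to express that $T$ belongs to the closed unit ball of $\bC^N$. One may ask that $T$ be a
\emph{column contraction}, $\sum_j T_j^*T_j\le I$, or a \emph{row contraction}, $\sum_j T_jT_j^*\le I$.
One may also ask that \emph{von Neumann's inequality}
\begin{equation}
  \label{eqn:vN}
  \|p(T)\|\le \sup_{x\in\bB_N}\|p(x)\|
\end{equation}
hold for all polynomials $p$ with matrix coefficients, where $\bB_N$ is the open Euclidean unit ball.
For $N=1$, the three conditions agree. In general, \eqref{eqn:vN} implies the first two, as one sees by
taking for $p$ the column or the row of the coordinate functions. For $N\ge2$, it is much stronger.
Drury \cite{Drury78} showed that row contractions need not satisfy \eqref{eqn:vN}, even up to a constant.
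Tuples that are both row and column contractions were studied by Dey, Gupta and Kumar \cite{DGK26},
and Kumar and Mal \cite{KM26} recently showed that they can violate \eqref{eqn:vN} as well.

This article is concerned with tuples of multiplication operators on complete Pick spaces, such as the
Dirichlet space and the Drury--Arveson space $H^2_d$. A space has the \emph{column-row property with
constant $c$} if every contractive column of multipliers forms a row of norm at most $c$.
Trent \cite{Trent04} established this for the Dirichlet space with $c=\sqrt{18}$. Aleman, Hartz,
M\textsuperscript{c}Carthy and Richter \cite{AHMR21} did so for standard weighted Besov spaces on the ball,
with a constant depending on the space. Hartz \cite{Hartz23} then proved that every normalized complete
Pick space has the column-row property with constant $1$. He proved, more generally, the
\emph{column-matrix property}: arranging the entries of a column multiplier in a rectangular matrix
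does not increase the norm. To our knowledge, this is the strongest previous result in this direction.
The property fails in the full Fock space \cite{AJP20}, and it has been studied for other operator spaces
by Ray and Sarkar \cite{RS23}.

Hartz's theorem says that contractive column multipliers satisfy \eqref{eqn:vN} for certain linear
polynomials $p$. Our main result is that they satisfy it for all $p$. We write $\bB_\infty$ for the open
unit ball of $\ell^2$.

\begin{thm}
  \label{thm:main}
  Let $\cH$ be a normalized complete Pick space on a set $X$, let $N\in\bN\cup\{\infty\}$, and let
  $\Phi:X\to\bB_N$ be a contractive column multiplier of $\cH$. Let $\cE,\cF$ be Hilbert spaces and let
  $P:\bB_N\to B(\cE,\cF)$ be a bounded holomorphic function. Then $P\circ\Phi$ is a multiplier, and
  \begin{equation*}
    \|P\circ\Phi\|_{\Mult(\cH\otimes\cE,\cH\otimes\cF)}\le\sup_{x\in\bB_N}\|P(x)\|.
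  \end{equation*}
\end{thm}

The only contractive columns that do not map into the open ball are the constant unit vectors.
Constant columns also show that the right-hand side cannot be made smaller, and the choice $P(x)=x$ shows
that the hypothesis on $\Phi$ is necessary.

The proof is given in Section \ref{sec:proof} and outlined in Subsection \ref{ss:outline}.
It does not use the column-row property.

\subsection{Applications}

A \emph{spherical unitary} is a tuple $U$ of commuting normal operators with $\sum_jU_j^*U_j=I$.
Theorem \ref{thm:main} can be restated as a dilation theorem.

\begin{cor}
  \label{cor:dilation}
  Let $\varphi_1,\ldots,\varphi_N$ be multipliers of a normalized complete Pick space $\cH$, and let
  $T=(M_{\varphi_1},\ldots,M_{\varphi_N})$. Then $T$ is a column contraction if and only if there is a
  spherical unitary $U$ on a Hilbert space containing $\cH$ such that
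  $p(T)=P_\cH\,p(U)\big|_\cH$ for all polynomials $p$.
\end{cor}

Already for linear $P$, the theorem goes beyond the column-matrix property.

\begin{cor}
  \label{cor:linear}
  Let $\varphi_1,\ldots,\varphi_N$ be multipliers of a normalized complete Pick space, and let
  $A_1,\ldots,A_N\in B(\cE,\cF)$. Then
  \begin{equation*}
    \Big\|\sum_{j=1}^N M_{\varphi_j}\otimes A_j\Big\|
    \le\Big\|\sum_{j=1}^NM_{\varphi_j}^*M_{\varphi_j}\Big\|^{1/2}
    \sup_{x\in\bB_N}\Big\|\sum_{j=1}^Nx_jA_j\Big\|.
  \end{equation*}
\end{cor}

If the $A_j$ are the matrix units of a single row, this is the main theorem of \cite{Hartz23}. If they are
the matrix units of a rectangular matrix, it is the column-matrix property. For a nonlinear example, every
contractive column satisfies
\begin{equation*}
  \|\varphi_1\varphi_2\cdots\varphi_N\|_{\Mult(\cH)}\le N^{-N/2}.
\end{equation*}
For $N=3$, the corresponding inequality fails for some commuting tuples that are both row and column
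contractions \cite[Example 2.1]{KM26}.

Section \ref{sec:applications} contains the proofs of the corollaries and an extension of Corollary
\ref{cor:linear} to spaces with a complete Pick factor. In Section \ref{sec:counter}, we show that
Theorem \ref{thm:main}, and even the column-row property with constant $1$, can fail for powers of a
complete Pick kernel.

\section{Preliminaries}

\subsection{Multipliers and complete Pick spaces}

We refer to \cite{AM02} for background. Let $\cH$ be a reproducing kernel Hilbert space on $X$ with kernel
$K$. A function $\Psi:X\to B(\cE,\cF)$ is a contractive multiplier from $\cH\otimes\cE$ to $\cH\otimes\cF$
if and only if $K(x,y)(I-\Psi(x)\Psi(y)^*)$ is a positive kernel. In particular, this can be tested on
finite subsets of $X$, and it is preserved under pointwise limits in the weak operator topology.
We speak of a \emph{column} if $\cE=\bC$.

By \cite{AM00}, $\cH$ is a normalized complete Pick space if and only if
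\begin{equation}
  \label{eqn:CNP}
  K(x,y)=\frac1{1-\langle b(x),b(y)\rangle}
\end{equation}
for a map $b:X\to\bB_\infty$ that vanishes at some point. On such a space, contractive multipliers on
finite subsets extend to contractive multipliers on $X$.

\subsection{The Drury--Arveson space}

Let $d\in\bN$. The space $H^2_d$ has kernel $(1-\langle z,w\rangle)^{-1}$ on $\bB_d$ and orthonormal basis
$e_\beta=(|\beta|!/\beta!)^{1/2}z^\beta$. The following facts are standard; see \cite{Arveson98,Hartz22}.

We write $k_m$ for the homogeneous part of degree $m$ of a function $k$, and use the notation
$k_{\le m}$, $k_{>m}$ and so on accordingly. Homogeneous polynomials of degree $m$ are isometrically
identified with symmetric tensors of order $m$, in such a way that multiplication becomes the symmetrized
tensor product. Hence
\begin{equation}
  \label{eqn:homogeneous}
  \|uk\|\le\|u\|\,\|k\|\quad\text{if $u$ is homogeneous.}
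\end{equation}
Here, one of the two factors may be vector-valued.

Let $S_j=M_{z_j}$ and $R=\sum_jz_j\partial_j$. On polynomials,
\begin{equation}
  \label{eqn:basic}
  \partial_j=(R+1)S_j^*,\qquad(z_i\partial_j)^*=z_j\partial_i,\qquad
  \sum_{|\beta|=m}M_{e_\beta}M_{e_\beta}^*k=k_{\ge m}.
\end{equation}
Summing the last identity over $m$, we get
\begin{equation}
  \label{eqn:sums}
  \sum_\beta M_{e_\beta}M_{e_\beta}^*=R+1,\qquad
  2\sum_\beta M_{e_\beta}(R+1)M_{e_\beta}^*=(R+1)(R+2).
\end{equation}
Unitary changes of variables act isometrically. By averaging over rotations, passing from a multiplier
$\Psi$ to a homogeneous part, to a Fej\'er mean, or to $\Psi(r\,\cdot)$ with $0<r<1$ does not increase the
multiplier norm.

We need the following case of the commutant lifting theorem of Ball, Trent and Vinnikov
\cite[Theorem 5.1]{BTV01}.

\begin{thm}
  \label{thm:lifting}
  Let $\mathcal M\subset H^2_d\otimes\bC^N$ be a closed subspace that is invariant under $S_1,\ldots,S_d$.
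  Every contraction $H^2_d\to(H^2_d\otimes\bC^N)/\mathcal M$ that intertwines the actions of
  $S_1,\ldots,S_d$ has the form $k\mapsto\Theta k+\mathcal M$ for a contractive column multiplier $\Theta$.
\end{thm}

\subsection{Truncation}

Let $\cP=\cP_{d,n}\subset H^2_d$ be the space of polynomials of degree at most $n$, and let
$\fm=\{k\in\cP:k(0)=0\}$. If $\Psi$ is a matrix of power series and $k$ is a column with entries in $\cP$, put
\begin{equation*}
  T_\Psi k=(\Psi k)_{\le n}.
\end{equation*}
Juxtaposition always denotes the ordinary, untruncated product. The map $\Psi\mapsto T_\Psi$ is
multiplicative, and $T_\Psi$ depends only on $\Psi_{\le n}$. For a multiplier $\Psi$, the operator
$T_\Psi^*$ is the restriction of $M_\Psi^*$. The remarks about rotations apply to $\|T_\Psi\|$ as well.
By Theorem \ref{thm:lifting}, a column $\Phi\in\cP^N$ with $\|T_\Phi\|\le1$ is the truncation of a
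contractive column multiplier of $H^2_d$.

We let $E_m$ be the projection of $\cP$ onto the homogeneous polynomials of degree $m$, and we write
$\psi\otimes\chi$ for the operator $\langle\cdot,\chi\rangle\psi$. Operators on $\fm$ are extended by zero
on the constants, and operators act on vector-valued functions componentwise. For $A\in B(\cP)$, let
\begin{equation*}
  \sigma(A)=\sum_{j=1}^dT_{z_j}AT_{z_j}^*.
\end{equation*}
The map $\sigma$ is positive, contractive and nilpotent, and $\sigma(E_m)=E_{m+1}$, where $E_{n+1}=0$.

\section{Proof of main result}
\label{sec:proof}

\subsection{Brief outline}
\label{ss:outline}

Hartz's proof is based on the Schur algorithm. To run that algorithm with a general function $P$, one would
want contractive solutions of Gleason's problem in $H^\infty(\bB_N)$, and these do not exist \cite{HRS22}.
We use a variational argument instead.

Suppose that the theorem fails for a polynomial $p$. We maximize the norm of $p(\Phi(r\,\cdot))$ on
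$\cP_{d,n}$, with a penalty term that keeps $\Phi$ strictly contractive. The number of variables $d$ is chosen
so that the maximum is almost as large as possible. The first variation is recorded by a self-adjoint
operator $\Lambda$. Since nothing much can be gained by adding variables, the complete Pick property forces
$\Lambda$ to be almost positive.

We then compute the second variation under complex linear changes of the variables. It consists of an explicit
term, and of terms that arise because the extremal vectors move. An inequality for symmetric tensors shows that
the latter have a favorable sign. After summing over a suitable family of directions, the explicit term is
strictly positive, unless $p(\Phi(r\,\cdot))$ behaves like a function of one variable or like a polynomial of
degree one. In these two cases, von Neumann's inequality can be checked directly.

Summing second variations over a Lie algebra of vector fields is a method of Lawson and Simons \cite{LS73}.
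Our choice of vector fields was suggested by the Wehrl-type inequality of Lieb and Solovej \cite{LS16}, and
a maximum principle of a different kind underlies Hartz's proof of von Neumann's inequality for weighted shifts
\cite{Hartz17}. None of these results is needed below.

\subsection{Reductions}

\begin{lem}
  \label{lem:reduction}
  It is enough to prove Theorem \ref{thm:main} when $\cH=H^2_d$, when $d$ and $N$ are finite, and when
  $P$ is a polynomial with matrix coefficients.
\end{lem}

\begin{proof}
  We must estimate the multiplier norm of $P\circ\Phi$ on a finite set $X_0\subset X$. The set $\Phi(X_0)$
  spans a finite-dimensional space, so we may take $N<\infty$. Compressing $P$ to finite-dimensional subspaces
  of $\cE$ and $\cF$ and passing to Fej\'er means, we may assume that $P$ is a matrix polynomial.
  With $b$ as in \eqref{eqn:CNP}, we can regard $b(X_0)$ as a subset of $\bB_d$ for some finite $d$.
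  Since $1\in\cH$, the value $\Phi(x)$ depends only on $b(x)$. By the complete Pick property of $H^2_d$, there is
  a contractive column multiplier $\widetilde\Phi$ of $H^2_d$ with $\widetilde\Phi\circ b=\Phi$ on $X_0$.
  Apply the special case to $s\widetilde\Phi$, restrict to $b(X_0)$ and let $s\uparrow1$.
\end{proof}

For the rest of this section, we fix $N\in\bN$ and a matrix polynomial $p$ with $\|p(x)\|\le1$ on $\bB_N$.
Let $C_p\ge1$ be an upper bound for the sum of the norms of its coefficients. Then $\|p(T)\|\le C_p$ for all
tuples $T$ of commuting contractions. We also fix $r\in(0,1)$, to be specified in Subsection \ref{ss:extremal},
and we write
\begin{equation*}
  (Dk)(z)=k(rz).
\end{equation*}

\subsection{Low and high degrees}

We first verify the desired inequality in two extreme situations.

\begin{lem}
  \label{lem:low}
  If $\Phi\in\cP_{d,1}^N$ and $\|T_\Phi\|<1$, then $\|T_{p(\Phi)}\|\le1$ on $\cP_{d,1}$.
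\end{lem}

\begin{proof}
  Write $\Phi=a+\sum_jz_jb_j$ and $p(\Phi)_{\le1}=y_0+\sum_jz_jy_j$. Let
  \begin{equation*}
    t_j=\frac1{1-\|a\|^2}\,\sup_{\zeta\in\bC}\big(\|b_j+\zeta a\|^2-|\zeta|^2\big)\ge0.
  \end{equation*}
  Applying $T_\Phi$ to $1+\sum_j\zeta_jz_j$ shows that $\sum_jt_j\le1$. If $t_j>0$, then by definition of $t_j$,
  the column $a+\lambda b_j/\sqrt{t_j}$ acts contractively on $\cP_{1,1}$. It is therefore the truncation of a
  holomorphic map from the disc into $\bB_N$. Composing this map with $p$, we see that
  $y_0+\lambda y_j/\sqrt{t_j}$ acts contractively on $\cP_{1,1}$. Hence, for all vectors $v_0,v_j$,
  \begin{equation*}
    t_j\|y_0v_0\|^2+\|y_jv_0+y_0v_j\|^2\le t_j\|v_0\|^2+\|v_j\|^2.
  \end{equation*}
  This also holds if $t_j=0$, as then $y_j=0$. Now sum over $j$ and use $\|y_0\|\le1$.
\end{proof}

\begin{lem}
  \label{lem:high}
  Let $B\in\bN$ and $\eta>0$. There is $t_0$, depending only on $p,r,B,\eta$, with the following property.
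  If $d\in\bN$, if $\Phi$ is a contractive column multiplier of $H^2_d$, and if all homogeneous parts of $k$
  have degree in $[t,t+B]$ for an integer $t\ge t_0$, then
  $\|p(D\Phi)k\|\le(1+\eta)\|k\|$.
\end{lem}

\begin{proof}
  Choose $m$ so that $\|p(x)\|^2\le1+\eta+\eta\|x\|^{2m}$ for all $x\in\bC^N$. The Fej\'er mean
  $\Psi=\sum_{j<L}(1-j/L)r^j\Phi_j$ is a contractive column multiplier at distance at most
  $L^{-1}\sum_jjr^j$ from $D\Phi$. So we can fix $L$, independently of $d$ and $\Phi$, such that
  $\|p(\Psi)-p(D\Phi)\|_{\Mult}\le\eta$.

  Integration against the Gaussian probability measure with density $(t/\pi)^de^{-t\|z\|^2}$ on $\bC^d$ gives
  the squared norm $\sum_jj!\,t^{-j}\|k_j\|^2$. On a range $t\le j\le t+B'$ with $B'$ fixed, the ratio of any
  two of the weights $j!\,t^{-j}$ tends to $1$ as $t\to\infty$. We integrate the pointwise inequality
  \begin{equation*}
    \|p(\Psi(z))k(z)\|^2\le(1+\eta)\|k(z)\|^2+\eta\|\Psi(z)^{\otimes m}\otimes k(z)\|^2.
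  \end{equation*}
  Since $\Psi^{\otimes m}$ is a contractive column multiplier, we obtain
  $\|p(\Psi)k\|^2\le(1+o(1))(1+2\eta)\|k\|^2$, uniformly in $d$ and $\Phi$. As $\eta$ was arbitrary, the lemma follows.
\end{proof}

Consequently, a vector that witnesses a violation of the theorem is barely affected by truncation.

\begin{lem}
  \label{lem:tail}
  Let $c_0>1$ and $\kappa>0$. The following holds for all sufficiently large $n$ and all $d$.
  Let $\Phi\in\cP^N$ satisfy $\|T_\Phi\|\le1$ and $c=\|T_{p(D\Phi)}\|\ge c_0$. Put $Y=c^{-1}p(D\Phi)$, let $g$ be a
  unit vector with $T_Y^*T_Yg=g$, and let $h=T_Yg$. Then
  \begin{equation*}
    \big\|((Dv)h)_{>n}\big\|^2\le\frac\kappa2\|v\|^2\qquad(v\in H^2_d).
  \end{equation*}
\end{lem}

\begin{proof}
  Let $B\in\bN$. Define $\chi(j)=0$ for $j\le n-2B$ and $\chi(j)=1$ for $j\ge n-B$, interpolate linearly, and
  write $\chi$ also for the operator $\chi(R)$. Since $\|T_{Y_j}\|\le C_pr^j$, we have
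  $\|[\chi,T_Y]\|\le C/B$ with $C=C_p\sum_jjr^j$. Extend $\Phi$ to a contractive multiplier. If $n$ is large in
  terms of $B$, then Lemma \ref{lem:high} with $1+\eta=\sqrt{c_0}$ gives
  $\|T_Y\chi g\|^2\le c_0^{-1}\|\chi g\|^2$. Therefore
  \begin{equation*}
    \|\chi g\|^2=\langle\chi T_Y^*T_Yg,\chi g\rangle\le c_0^{-1}\|\chi g\|^2+\frac{2C}B\|\chi g\|.
  \end{equation*}
  It follows that $\|h_{\ge n-B}\|\le\|\chi h\|\le\|\chi g\|+C/B\le C'/B$, where $C'$ depends only on $p,r,c_0$.
  By \eqref{eqn:homogeneous},
  \begin{equation*}
    \big\|((Dv)h)_{>n}\big\|^2\le\Big(\sum_jr^j\|v_j\|\,\|h_{>n-j}\|\Big)^2
    \le\frac{(C'/B)^2+r^{2B}}{1-r^2}\,\|v\|^2.
  \end{equation*}
  Choose $B$ large first, and then $n$.
\end{proof}

\subsection{Symmetric tensors}

Let $U=(U_{i_1\ldots i_j})\in H^2_d\otimes(\bC^d)^{\otimes j}$. We define $S^*U=(S_i^*U)_i$, which has one more
index, and for $j\ge1$,
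\begin{equation*}
  z\cdot U=\Big(\sum_iz_iU_{ii_2\ldots i_j}\Big)_{i_2\ldots i_j},\qquad\Delta(U)=\|U\|^2-\|z\cdot U\|^2.
\end{equation*}
The quadratic form $\Delta$ is positive semidefinite, and $\Delta(U)=\sum_m\Delta(U_m)$. Moreover,
$z\cdot S^*U=U-U(0)$. If $\phi$ is scalar-valued, then $S^{*j}\phi$ is symmetric in its $j$ indices.

\begin{lem}
  \label{lem:tensor}
  If $j\ge2$ and $U$ is symmetric in its indices, then $\Delta(z\cdot U)\le\Delta(U)$.
\end{lem}

\begin{proof}
  We may assume that $j=2$ and that $U$ is homogeneous of degree $m$. Regard $U$ as a tensor of order $m+2$
  that is symmetric in the first two slots and in the last $m$ slots. Let $\Pi$ be symmetrization in all slots,
  let $\Pi'$ be symmetrization in all slots except the second, and let $\Sigma$ interchange the first two slots.
  Then $\|z\cdot U\|=\|\Pi'U\|$ and $\|z\cdot(z\cdot U)\|=\|\Pi U\|$. With $U'=U-\Pi U$ and $a=\Pi'U'$, the claim
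  becomes $2\|a\|^2\le\|U'\|^2$.

  Since $\Pi'a=a$ and $\Pi a=0$, we have
  \begin{equation*}
    0=(m+2)\langle\Pi a,a\rangle=\|a\|^2+(m+1)\langle\Sigma a,a\rangle.
  \end{equation*}
  Thus $\langle\Sigma a,a\rangle\le0$. As $\Sigma U'=U'$, we conclude that
  $2\|a\|^2=\langle U',a+\Sigma a\rangle\le\sqrt2\,\|U'\|\,\|a\|$.
\end{proof}

For $v\in H^2_d$ and $\phi\in\cP$, define
\begin{equation*}
  \Gamma_v(\phi)=\Delta(v\,S^*\phi)=\sum_j\|v\,S_j^*\phi\|^2-\|v(\phi-\phi(0))\|^2.
\end{equation*}
For vector-valued $\phi$, we sum over the components. We also write $\Gamma_v$ for the positive operator on $\fm$
given by this quadratic form.

\begin{lem}
  \label{lem:Gamma}
  Let $v\in H^2_d$.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item If $\phi\in\fm$ has no linear term, then
      $-n\|v\|^2\|\phi\|^2\le\langle(\Gamma_v-\sigma(\Gamma_v))\phi,\phi\rangle\le0$.
    \item With $A=D\Gamma_vD$, we have
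      $r^2\Gamma_{Dv}\le A+(1-r^2)\sum_{j\ge1}\sigma^j(A)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $\phi\in\cP$ and $F=S^*\phi$.

  (a) Here $F(0)=0$, so $vF=z\cdot(v\,S^*F)$. The expression in question is
  $\Delta(vF)-\Delta(v\,S^*F)$, which is at most $0$ by Lemma \ref{lem:tensor}. It is at least $-\|v\,S^*F\|^2$, and
  $S^*F$ has fewer than $n$ homogeneous parts, so the lower bound follows from \eqref{eqn:homogeneous}.

  (b) Since $S^*D=rDS^*$, we have $\langle\sigma^j(A)\phi,\phi\rangle=r^2\Delta(v\,DS^{*j}F)$ for $j\ge0$.
  So we must show that
  \begin{equation}
    \label{eqn:Gamma_goal}
    \Delta((Dv)F)\le\Delta(v\,DF)+(1-r^2)\sum_{j\ge1}\Delta(v\,DS^{*j}F).
  \end{equation}
  Let $U^j=v\,D(F_{\ge j})$. This is obtained from the symmetric tensor $r^jv\,DS^{*j}F$ by $j$ contractions with $z$.
  By Lemma \ref{lem:tensor},
  \begin{equation}
    \label{eqn:Uj}
    \Delta(U^j)\le r^{2j}\Delta(v\,DS^{*j}F).
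  \end{equation}
  Put $\lambda_0=1$ and $\lambda_j=(1-r^2)r^{-2j}$ for $j\ge1$, so that $\sum_{j\le q}\lambda_j=r^{-2q}$. Then
  \begin{equation*}
    ((Dv)F)_m=\sum_{q=0}^mr^{m-q}v_{m-q}F_q=r^m\sum_{j=0}^m\lambda_j(U^j)_m.
  \end{equation*}
  The Cauchy--Schwarz inequality for $\Delta$ yields
  \begin{equation*}
    \Delta(((Dv)F)_m)\le r^{2m}\Big(\sum_{j=0}^m\lambda_j\Big)\sum_{j=0}^m\lambda_j\Delta((U^j)_m)
    =\sum_{j=0}^m\lambda_j\Delta((U^j)_m).
  \end{equation*}
  Summing over $m$ and applying \eqref{eqn:Uj} proves \eqref{eqn:Gamma_goal}.
\end{proof}

\subsection{Stationary pairs}

Both terms of our extremal problem will lead to the following structure.

\begin{defn}
  Let $\Psi$ be a matrix polynomial with $\|T_\Psi\|\le1$, and let $k$ be a column with entries in $\cP$.
  The pair $(\Psi,k)$ is \emph{stationary} if $k-T_\Psi^*T_\Psi k$ is constant.
\end{defn}

Given a stationary pair, put $\ell=T_\Psi k$ and $\varepsilon=\|k\|^2-\|\ell\|^2$. For every scalar polynomial $\psi$,
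\begin{equation}
  \label{eqn:stationary}
  \langle\psi k,k\rangle-\langle\psi\ell,\ell\rangle=\langle T_\psi k,k-T_\Psi^*T_\Psi k\rangle=\varepsilon\,\psi(0).
\end{equation}
Write $k^\beta=M_{e_\beta}^*k$ and $\ell^\beta=M_{e_\beta}^*\ell$. For $A\in B(\fm)$, define
\begin{equation*}
  \omega[A]=\sum_\beta\big(\langle A\ell^\beta,\ell^\beta\rangle-\langle Ak^\beta,k^\beta\rangle\big),
  \qquad\nu[A]=\sum_{j\ge0}\omega[\sigma^j(A)].
\end{equation*}
Thus $\omega[A]=\nu[A-\sigma(A)]$. By Parseval's identity and \eqref{eqn:sums}, for $\psi,\chi\in\fm$,
\begin{equation}
  \label{eqn:rank_one}
  \begin{split}
    \omega[\psi\otimes\chi]&=\langle M_\psi M_\chi^*\ell,\ell\rangle-\langle M_\psi M_\chi^*k,k\rangle,\\
    \nu[\psi\otimes\chi]&=\langle M_\psi(R+1)M_\chi^*\ell,\ell\rangle-\langle M_\psi(R+1)M_\chi^*k,k\rangle.
  \end{split}
\end{equation}
By a \emph{vector field}, we mean an operator $W=\sum_jw_j\partial_j$ whose coefficients are polynomials that vanish
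at $0$. For such $W$, let
\begin{equation*}
  \nu(W)=\sum_j\nu[(w_j)_{\le n}\otimes z_j].
\end{equation*}

\begin{lem}
  \label{lem:stationary}
  Let $(\Psi,k)$ be a stationary pair.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item The functionals $\omega$ and $\nu$ are positive.
    \item If $W$ is a vector field and $u$ is a scalar polynomial, then
      \begin{equation*}
        \langle W(u\ell),\ell\rangle-\langle W(uk),k\rangle=\langle u(W\Psi)k,\ell\rangle=\nu(uW).
      \end{equation*}
    \item If $v\in H^2_d$, then $\|vk\|^2-\|v\ell\|^2=\varepsilon\|v\|^2+\omega[\Gamma_v]$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (a) If $\psi\in\fm$, then $M_\psi^*$ annihilates constants, so $M_\psi^*k=T_\Psi^*M_\psi^*\ell$. Hence
  $\omega[\psi\otimes\psi]=\|M_\psi^*\ell\|^2-\|M_\psi^*k\|^2\ge0$.

  (b) Vector fields do not lower degrees, so modulo terms of degree greater than $n$, we have
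  $W(u\ell)=u(W\Psi)k+\Psi W(uk)$. Since $W(uk)$ vanishes at $0$, stationarity gives
  $\langle\Psi W(uk),\ell\rangle=\langle W(uk),k\rangle$. This proves the first equality. Applying it with
  $1$ and $uW$ in place of $u$ and $W$ shows that the middle term equals
  $\langle uW\ell,\ell\rangle-\langle uWk,k\rangle$. This is $\nu(uW)$, by \eqref{eqn:basic} and \eqref{eqn:rank_one}.

  (c) By continuity, we may assume that $v$ is a polynomial. Then $w=M_v^*v$ is a polynomial with $w(0)=\|v\|^2$.
  (This is essentially the Sarason function of $v$; compare \cite{AHMR17}.) For $\phi\in\cP$ and
  $\phi^\beta=M_{e_\beta}^*\phi$, we have $\phi^\beta(0)=\langle\phi,e_\beta\rangle$ and
  \begin{equation*}
    \Gamma_v(\phi^\beta)=\|v\,S^*\phi^\beta\|^2-\|v\phi^\beta\|^2
    +2\Re\big(\overline{\phi^\beta(0)}\,\langle\phi,e_\beta w\rangle\big)-|\phi^\beta(0)|^2\|v\|^2.
  \end{equation*}
  Summed over $|\beta|=j$, the first two terms give $\|v\,S^{*(j+1)}\phi\|^2-\|v\,S^{*j}\phi\|^2$, which telescopes.
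  Therefore
  \begin{equation*}
    \sum_\beta\Gamma_v(\phi^\beta)=-\|v\phi\|^2+2\Re\langle w\phi,\phi\rangle-\|v\|^2\|\phi\|^2.
  \end{equation*}
  Apply this to the components of $\ell$ and of $k$, subtract, and use \eqref{eqn:stationary}.
\end{proof}

\subsection{The extremal problem}
\label{ss:extremal}

For $\Phi\in\cP^N$ with $\|T_\Phi\|\le1$, we consider the Szeg\H{o}-type quantity
\begin{equation*}
  e(\Phi)=\inf\{\|k\|^2-\|T_\Phi k\|^2:k\in\cP,\ k(0)=1\}\in[0,1].
\end{equation*}

\begin{lem}
  \label{lem:barrier}
  Suppose that $e=e(\Phi)\ge e_0>0$. Then $I-T_\Phi^*T_\Phi\ge\gamma_0I$ for some $\gamma_0>0$ that depends only on
  $n$ and $e_0$. The infimum is attained at a unique $f\in\cP$, the pair $(\Phi,f)$ is stationary with
  $\varepsilon=e$, and $1/f$ is a multiplier of $H^2_d$.
\end{lem}

\begin{proof}
  The map $k\mapsto(T_\Phi k_{\le n},\sqrt e\,k(0))$ is a contraction from $H^2_d$ to $\cP^N\oplus\bC$. By Theorem
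  \ref{thm:lifting}, there is a contractive column multiplier $(\widetilde\Phi,a)$ with
  $\widetilde\Phi_{\le n}=\Phi$ and $a(0)=\sqrt e$. Then $I-T_\Phi^*T_\Phi\ge T_a^*T_a$. We can write
  $T_a=\sqrt e(I-Z)$ with $Z^{n+1}=0$ and $\|Z\|\le2/\sqrt e$, so $\|T_a^{-1}\|$ is bounded in terms of $n$ and $e_0$.
  This proves the first claim. Hence there is a unique minimizer $f$, and its minimality says that
  $(I-T_\Phi^*T_\Phi)f\perp\fm$. Finally,
  \begin{equation*}
    \|f\|^2\ge\|\widetilde\Phi f\|^2+\|af\|^2\ge\|T_\Phi f\|^2+|(af)(0)|^2=\|f\|^2.
  \end{equation*}
  So $af$ is the constant $\sqrt e$.
\end{proof}

\emph{From here to the end of Section \ref{sec:proof}, we assume that $\|p(\Phi^0)\|_{\Mult}>1$ for a contractive
column multiplier $\Phi^0$ of some $H^2_{d_0}$.}

The multiplier norm is lower semicontinuous under pointwise convergence. So we can choose $r\in(0,1)$ and
$c_0>1$ with $\|p(rD\Phi^0)\|_{\Mult}>c_0$. For $\kappa>0$, let
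\begin{equation*}
  J(\Phi)=\log\|T_{p(D\Phi)}\|^2+\kappa\log e(\Phi)\qquad(\Phi\in\cP_{d,n}^N,\ \|T_\Phi\|\le1).
\end{equation*}
Since $e(r\Phi^0_{\le n})\ge1-r^2$, we can fix $\kappa$ so small that $J(r\Phi^0_{\le n})>2\log c_0$ for all large $n$.
We fix such an $n\ge2$ for which Lemma \ref{lem:tail} also holds. In what follows, a \emph{constant} may depend on
$p,r,c_0,\kappa$ and $n$, but not on $d$.

For each $d$, the function $J$ is upper semicontinuous on a compact set, so it has a maximum. Let $J_\infty$ be the
supremum of these maxima over $d$. Then $2\log c_0<J_\infty\le2\log C_p$. Let $\eta>0$ be small. Choose $d$, and a
maximizer $\Phi$ for this $d$, such that
\begin{equation}
  \label{eqn:near_max}
  J(\Phi)\ge J_\infty-\eta>2\log c_0.
\end{equation}
Then $c=\|T_{p(D\Phi)}\|\ge c_0$ and $e=e(\Phi)\ge C_p^{-2/\kappa}$. In particular, the number $\gamma_0$ of Lemma
\ref{lem:barrier} is a constant, and $\Phi$ is an interior point of the domain of $J$. We put $\mu=\kappa/e$.

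We now have two stationary pairs.
\begin{itemize}
  \item The first is $(\Phi,f)$, with $f$ as in Lemma \ref{lem:barrier}. We write $G=T_\Phi f$ and
    $Q_1(k)=\|k\|^2-\|T_\Phi k\|^2$, and we call its functionals $\omega_1,\nu_1$. Note that $\|f\|^2\le1/\gamma_0$.
  \item The second is $(Y,g)$, with $Y,g$ and $h=T_Yg$ as in Lemma \ref{lem:tail}. Here $\varepsilon=0$. We write
    $Q_2(k)=\|k\|^2-\|T_Yk\|^2$, and we call its functionals $\omega_2,\nu_2$.
\end{itemize}
Unitary changes of variables preserve $J$, so we may assume that
\begin{equation}
  \label{eqn:diagonal}
  \nu_2[z_i\otimes z_j]=0\qquad(i\ne j).
\end{equation}
Define a self-adjoint operator $\Lambda$ on $\fm$ by
\begin{equation*}
  \tr(\Lambda A)=r^{-2}\nu_2[DAD]-\mu\,\nu_1[A]\qquad(A\in B(\fm)),
\end{equation*}
and let $\Lambda_-\ge0$ be its negative part.

\begin{lem}
  \label{lem:first_order}
  Every vector field $W$ satisfies $\nu_2(DWD^{-1})=\mu\,\nu_1(W)$. In particular, $\Lambda z_j=0$ for all $j$.
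\end{lem}

\begin{proof}
  The function $\Phi'\mapsto\log\|T_{p(D\Phi')}g\|^2+\kappa\log e(\Phi')$ is smooth near $\Phi$. It is at most $J$, with
  equality at $\Phi$, so $\Phi$ is a critical point. Its derivative in the direction $(W\Phi)_{\le n}$ is
  \begin{equation*}
    2\Re\langle(DWD^{-1}Y)g,h\rangle-2\mu\Re\langle(W\Phi)f,G\rangle.
  \end{equation*}
  Use this for $W$ and $iW$, and apply Lemma \ref{lem:stationary}\,(b). If $W=w\partial_j$ with $w\in\fm$, then
  $DWD^{-1}=r^{-1}(Dw)\partial_j$, and the identity reads $\langle\Lambda w,z_j\rangle=0$.
\end{proof}

The next lemma expresses that $Y$ is far from being a function of one variable or of degree one.

\begin{lem}
  \label{lem:nondegenerate}
  There is a constant $\gamma\in(0,\tfrac12)$ such that $\nu_2[E_2]\ge\gamma$ and
  \begin{equation*}
    \gamma\le\sum_{j\ne i}\nu_2[z_j\otimes z_j]\le\nu_2[E_1]\le n\qquad(1\le i\le d).
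  \end{equation*}
\end{lem}

\begin{proof}
  First, $\nu_2[E_1]=\nu_2(R)=\langle Rh,h\rangle-\langle Rg,g\rangle\le n$.

  Fix $i$, let $W=\sum_{j\ne i}z_j\partial_j$, and put $\vartheta(s)=\log\|e^{sW}T_Ye^{-sW}\|$. This depends only on $\Re s$,
  so it is convex on the real line by the three lines theorem. The operator in question is $T_{e^{sW}Y}$.
  Testing it on $g$ and using Lemma \ref{lem:stationary}\,(b), we get $\vartheta(s)\ge s\,\nu_2(W)+O(s^2)$. Since
  $\vartheta(0)=0$, convexity gives $\vartheta(s)\ge s\,\nu_2(W)$ for all real $s$.

  Let $y^{(m)}$ be the part of $cY$ that has degree $m$ in the variables $z_j$ with $j\ne i$. By averaging,
  $\|T_{y^{(m)}}\|\le C_p$. Extending $\Phi$ to a contractive multiplier, we see that $y^{(0)}$ agrees up to degree $n$
  with a function of $z_i$ that is bounded by $1$ on the disc. So $\|T_{y^{(0)}}\|\le1$, by von Neumann's inequality
  for one contraction. Hence $ce^{\vartheta(s)}\le1+C_pe^s/(1-e^s)$ for $s<0$. Choose a constant $s_0<0$ for which the
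  right-hand side is at most $\sqrt{c_0}$. Then $\vartheta(s_0)\le-\frac12\log c_0$, and so
  $\nu_2(W)\ge\log c_0/(2|s_0|)$. This proves the displayed inequalities.

  Finally, \eqref{eqn:basic} and \eqref{eqn:rank_one} show that
  \begin{equation*}
    \omega_2[E_m]=\|h_{\ge m}\|^2-\|g_{\ge m}\|^2=\|g_{<m}\|^2-\|h_{<m}\|^2.
  \end{equation*}
  Lemma \ref{lem:low}, applied to $(D\Phi)_{\le1}$, gives $\|h_{<2}\|\le c_0^{-1}\|g_{<2}\|$. Therefore
  \begin{equation*}
    \nu_2[E_2]\ge\omega_2[E_2]\ge(1-c_0^{-2})\|g(0)\|^2\ge(1-c_0^{-2})\,\omega_2[E_1].
  \end{equation*}
  As $\nu_2[E_1]=\omega_2[E_1]+\nu_2[E_2]$, it follows that $\nu_2[E_2]\ge\frac12(1-c_0^{-2})\,\nu_2[E_1]$.
\end{proof}

\subsection{Adding variables}

We now use that $d$ was chosen almost optimally.

\begin{lem}
  \label{lem:variables}
  There is a constant $C$ such that $\tr\Lambda_-\le C\sqrt\eta$ for all sufficiently small $\eta$.
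\end{lem}

\begin{proof}
  Let $\psi_1,\ldots,\psi_m\in\fm$ be such that $A=\sum_l\psi_l\otimes\psi_l\le I$. For $t>0$, define
  \begin{equation*}
    \pi_t:H^2_{d+m}\to\cP,\qquad\pi_tk=\big(k(z,\sqrt t\,\psi_1(z),\ldots,\sqrt t\,\psi_m(z))\big)_{\le n}.
  \end{equation*}
  This map is surjective, it depends only on $k_{\le n}$, and it is multiplicative up to degree $n$. Let $\|\cdot\|_t$ be the
  quotient norm on $\cP$, so that $\|k\|_t^2=\langle(\pi_t\pi_t^*)^{-1}k,k\rangle$. The positive map
  $\theta(Z)=\sum_lT_{\psi_l}ZT_{\psi_l}^*$ has norm at most $n+1$, because
  \begin{equation*}
    \langle\theta(I)k,k\rangle=\sum_\beta\langle AM_{e_\beta}^*k,M_{e_\beta}^*k\rangle\le\langle(R+1)k,k\rangle.
  \end{equation*}
  It commutes with $\sigma$, and $\theta(E_n)=0$. Applying $\pi_t$ to the monomial basis, we find that
  \begin{equation*}
    \pi_t\pi_t^*=\sum_{j=0}^n(\sigma+t\theta)^j(E_0)=I+t\,\theta(R+1)+O(t^2).
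  \end{equation*}
  Here and in the rest of this proof, the implied constants are independent of $d$ and $m$. Thus
  \begin{equation}
    \label{eqn:norm_t}
    \|k\|_t^2=\|k\|^2-t\langle\theta(R+1)k,k\rangle+O(t^2)\|k\|^2.
  \end{equation}

  By \eqref{eqn:rank_one} and \eqref{eqn:norm_t}, we have $\|f\|_t^2-\|G\|_t^2=e+t\,\nu_1[A]+O(t^2)$. If $k'\in\fm$, then
  $Q_1(f+k')=e+Q_1(k')\ge e+\gamma_0\|k'\|^2$, and hence
  \begin{equation*}
    \|f+k'\|_t^2-\|T_\Phi(f+k')\|_t^2\ge e+t\,\nu_1[A]+\gamma_0\|k'\|^2-O(t\|k'\|+t\|k'\|^2+t^2).
  \end{equation*}
  Therefore, if $t$ is smaller than a suitable constant, then
  \begin{equation*}
    \|k\|_t^2-\|T_\Phi k\|_t^2\ge e_t|k(0)|^2\quad(k\in\cP),\qquad\text{where }e_t=e+t\,\nu_1[A]-O(t^2)>0.
  \end{equation*}
  So $k\mapsto(T_\Phi\pi_tk,\sqrt{e_t}\,k(0))$ is a contraction from $H^2_{d+m}$ into
  $(\cP,\|\cdot\|_t)^N\oplus\bC$. Theorem \ref{thm:lifting}, followed by truncation, gives
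  $\widehat\Phi\in\cP_{d+m,n}^N$ with
  \begin{equation*}
    \|T_{\widehat\Phi}\|\le1,\qquad\pi_t\widehat\Phi=\Phi,\qquad e(\widehat\Phi)\ge e_t.
  \end{equation*}

  Define $\pi_t'$ and $\|\cdot\|_t'$ in the same way from the polynomials $r^{-1}D\psi_l$. The corresponding operator is
  $r^{-2}DAD\le I$. Since $\pi_t'D=D\pi_t$, we have $\pi_t'\,p(D\widehat\Phi)=cY_{\le n}$. We test $T_{p(D\widehat\Phi)}$ on the
  preimage of $g$ of minimal norm. Together with \eqref{eqn:rank_one} and \eqref{eqn:norm_t}, this yields
  \begin{equation*}
    \|T_{p(D\widehat\Phi)}\|^2\ge c^2\Big(\frac{\|h\|_t'}{\|g\|_t'}\Big)^2=c^2\big(1-t\,r^{-2}\nu_2[DAD]+O(t^2)\big).
  \end{equation*}
  Combining the two estimates, we obtain
  \begin{equation*}
    J_\infty\ge J(\widehat\Phi)\ge J(\Phi)-t\tr(\Lambda A)-O(t^2).
  \end{equation*}
  Let $A$ be the projection onto the range of $\Lambda_-$. Then $t\tr\Lambda_-\le\eta+O(t^2)$ by \eqref{eqn:near_max}, and we
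  take $t=\sqrt\eta$.
\end{proof}

From now on, $\eta$ is so small that $n\tr\Lambda_-\le\kappa/2$. This allows us to compare the two quadratic forms.

\begin{prop}
  \label{prop:comparison}
  For all $u\in\cP$, we have $\mu\,Q_1(T_uf)\ge Q_2(T_{Du}\,g)$.
\end{prop}

\begin{proof}
  By Lemma \ref{lem:barrier}, $v=(T_uf)/f$ belongs to $H^2_d$. It satisfies $v_{\le n}=u$ and $vf=T_uf$, as well as
  $(vG)_{\le n}=T_\Phi T_uf$. Lemma \ref{lem:stationary}\,(c) therefore gives
  \begin{equation*}
    \mu\,Q_1(T_uf)\ge\mu\big(\|vf\|^2-\|vG\|^2\big)=\kappa\|v\|^2+\mu\,\omega_1[\Gamma_v].
  \end{equation*}
  With $Z=\Gamma_v-\sigma(\Gamma_v)$, the definition of $\Lambda$ shows that
  \begin{equation*}
    \mu\,\omega_1[\Gamma_v]=\mu\,\nu_1[Z]=r^{-2}\nu_2[DZD]-\tr(\Lambda Z).
  \end{equation*}
  By Lemma \ref{lem:first_order}, the functions in the range of $\Lambda$ have no linear term. Evaluating the trace in an
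  eigenbasis of $\Lambda$ and using Lemma \ref{lem:Gamma}\,(a), we get
  \begin{equation*}
    \tr(\Lambda Z)\le n\|v\|^2\tr\Lambda_-\le\frac\kappa2\|v\|^2.
  \end{equation*}
  Next, $DZD=A-r^2\sigma(A)$ with $A=D\Gamma_vD$. By Lemma \ref{lem:Gamma}\,(b) and Lemma \ref{lem:stationary},
  \begin{equation*}
    r^{-2}\nu_2[DZD]=r^{-2}\omega_2\Big[A+(1-r^2)\sum_{j\ge1}\sigma^j(A)\Big]
    \ge\omega_2[\Gamma_{Dv}]=\|(Dv)g\|^2-\|(Dv)h\|^2.
  \end{equation*}
  Finally, Lemma \ref{lem:tail} gives
  \begin{equation*}
    \|(Dv)g\|^2-\|(Dv)h\|^2\ge Q_2(T_{Du}\,g)-\big\|((Dv)h)_{>n}\big\|^2\ge Q_2(T_{Du}\,g)-\frac\kappa2\|v\|^2.
  \end{equation*}
  The multiples of $\|v\|^2$ cancel when these estimates are combined.
\end{proof}

\subsection{The second variation}

\begin{lem}
  \label{lem:second_order}
  Let $V$ be a linear combination of the vector fields $z_i\partial_j$ with $\nu_2(V)=0$. Then
  \begin{equation*}
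    \|Vh\|^2-\|Vg\|^2\le\mu\big(\|VG\|^2-\|Vf\|^2\big).
  \end{equation*}
\end{lem}

\begin{proof}
  In this proof, $d$ is fixed and the error terms may depend on it. The adjoint $V^*$ is again a linear combination of
  the $z_i\partial_j$, and both $V$ and $V^*$ commute with $D$. By Lemma \ref{lem:first_order}, $\nu_1(V)=0$ and
  \begin{equation}
    \label{eqn:cross}
    \nu_2((Du)V)=\mu\,\nu_1(uV),\qquad\nu_2((Du)V^*)=\mu\,\nu_1(uV^*)\qquad(u\in\fm).
  \end{equation}
  For $\tau\in\bC$, the operator $e^{\tau V}$ is a linear change of variables. Let $\Phi^\tau=e^{\tau V}\Phi$ and
  $Y^\tau=e^{\tau V}Y$. Then $p(D\Phi^\tau)=cY^\tau$, and $\|T_{\Phi^\tau}\|<1$ for small $\tau$.

  Consider first any stationary pair $(\Psi,k)$ with $\nu(V)=0$. Put
  $Q^\tau(k')=\|e^{\tau V}k'\|^2-\|e^{\tau V}T_\Psi k'\|^2$ and $Q=Q^0$. Let $u,u'\in\fm$ and
  $k^\tau=k+\tau T_uk+\bar\tau T_{u'}k$. We expand $Q^\tau(k^\tau)$ in powers of $\tau$ and $\bar\tau$. The constant term is
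  $\varepsilon$. The linear terms vanish, by stationarity and because $\nu(V)=0$. By Lemma \ref{lem:stationary}\,(b), the
  coefficient of $|\tau|^2$ is
  \begin{equation}
    \label{eqn:coefficient}
    \|Vk\|^2-\|V\ell\|^2+Q(T_uk)+Q(T_{u'}k)-2\Re\nu(uV^*)-2\Re\nu(u'V).
  \end{equation}

  Now $e(\Phi^\tau)$ is the minimum of the positive definite form $Q_1^\tau$ on $\{k'\in\cP:k'(0)=1\}$. The minimizer is
  real analytic in $\tau$, and $T_f$ is invertible. So the minimizer equals $f^\tau+O(|\tau|^2)$, where
  $f^\tau=f+\tau T_uf+\bar\tau T_{u'}f$ for certain $u,u'\in\fm$. Thus $e(\Phi^\tau)=Q_1^\tau(f^\tau)+O(|\tau|^4)$, and
  \begin{equation*}
    \kappa\log e(\Phi^\tau)=\kappa\log e+\mu\big(Q_1^\tau(f^\tau)-e\big)+O(|\tau|^3).
  \end{equation*}
  With these same $u$ and $u'$, put $g^\tau=g+\tau T_{Du}\,g+\bar\tau T_{Du'}\,g$. Testing $T_{Y^\tau}$ on $e^{\tau V}g^\tau$ gives
  \begin{equation*}
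    \log\|T_{Y^\tau}\|^2\ge\log\Big(1-\frac{Q_2^\tau(g^\tau)}{\|e^{\tau V}g^\tau\|^2}\Big)=-Q_2^\tau(g^\tau)+O(|\tau|^3).
  \end{equation*}
  Since $\Phi$ maximizes $J$, it follows that
  \begin{equation*}
    0\ge J(\Phi^\tau)-J(\Phi)\ge\mu\big(Q_1^\tau(f^\tau)-e\big)-Q_2^\tau(g^\tau)+O(|\tau|^3).
  \end{equation*}
  Averaging over the argument of $\tau$, we see that the coefficient of $|\tau|^2$ on the right is at most $0$.
  We compute it from \eqref{eqn:coefficient}. The terms containing $\nu_1$ and $\nu_2$ cancel by \eqref{eqn:cross}. The terms
  containing $Q_1$ and $Q_2$ have a nonnegative sum by Proposition \ref{prop:comparison}. What remains is the asserted inequality.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  By Lemma \ref{lem:reduction}, it suffices to derive a contradiction from the assumption made in Subsection
  \ref{ss:extremal}. Let $\rho_i=\nu_2[z_i\otimes z_i]/\nu_2[E_1]$. Then $\rho_i\ge0$ and $\sum_i\rho_i=1$, and
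  $1-\rho_i\ge\gamma/n$ by Lemma \ref{lem:nondegenerate}. In view of \eqref{eqn:diagonal}, Lemma \ref{lem:second_order}
  applies to each of the vector fields
  \begin{equation*}
    V_{ij}=z_i\partial_j\quad(i\ne j),\qquad V_{ii}=z_i\partial_i-\rho_iR.
  \end{equation*}
  The monomial $z^\alpha$ is an eigenvector of $\sum_{i,j}V_{ij}^*V_{ij}$, with eigenvalue
  \begin{equation*}
    \sum_{i\ne j}(\alpha_i+1)\alpha_j+\sum_i(\alpha_i-\rho_i|\alpha|)^2=\sum_{i,j}t_{ij}\alpha_i\alpha_j+(d-1)|\alpha|,
  \end{equation*}
  where $t_{ij}=1-\rho_i-\rho_j+\sum_l\rho_l^2$. Hence
  \begin{equation}
    \label{eqn:casimir}
    \sum_{i,j}V_{ij}^*V_{ij}=\sum_{i,j}t_{ij}\,z_iz_j\partial_i\partial_j+W,
  \end{equation}
  where $W$ is a linear combination of the $z_j\partial_j$. We have $t_{ii}\ge(1-\rho_i)^2$, and for $i\ne j$,
  $t_{ij}\ge1-\rho_i-\rho_j+\rho_i^2+\rho_j^2\ge\frac12$. Thus
  \begin{equation*}
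    (\gamma/n)^2\le t_{ij}\le2\qquad(1\le i,j\le d).
  \end{equation*}

  Let
  \begin{equation*}
    A=\sum_{i,j}t_{ij}\sum_{m\ge0}\sigma^m(z_iz_j\otimes z_iz_j).
  \end{equation*}
  This operator commutes with each $E_m$ and vanishes in degrees $0$ and $1$. Since
  $\sum_{i,j}z_iz_j\otimes z_iz_j=E_2$, we have $(\gamma/n)^2E_2\le A\le2I$. By \eqref{eqn:basic} and \eqref{eqn:sums},
  \begin{equation*}
    z_iz_j\partial_i\partial_j=S_iS_j(R+1)(R+2)S_i^*S_j^*=2\sum_\beta M_{e_\beta z_iz_j}(R+1)M_{e_\beta z_iz_j}^*.
  \end{equation*}
  So \eqref{eqn:rank_one}, \eqref{eqn:casimir} and Lemma \ref{lem:stationary}\,(b) show that every stationary pair satisfies
  \begin{equation*}
    \sum_{i,j}\big(\|V_{ij}\ell\|^2-\|V_{ij}k\|^2\big)=2\nu[A]+\nu(W).
  \end{equation*}

  We now sum the inequality of Lemma \ref{lem:second_order} over all $V_{ij}$. The terms involving $W$ cancel, because
  $\nu_2(W)=\mu\,\nu_1(W)$ by Lemma \ref{lem:first_order}. This leaves
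  \begin{equation*}
    0\ge\nu_2[A]-\mu\,\nu_1[A]=\tr(\Lambda A)+\nu_2[A-r^{-2}DAD].
  \end{equation*}
  Here $\tr(\Lambda A)\ge-2\tr\Lambda_-$, while
  \begin{equation*}
    A-r^{-2}DAD=\sum_{m\ge2}(1-r^{2m-2})AE_m\ge(1-r^2)(\gamma/n)^2E_2.
  \end{equation*}
  Lemmas \ref{lem:nondegenerate} and \ref{lem:variables} now give
  \begin{equation*}
    (1-r^2)\,\gamma^3n^{-2}\le2\tr\Lambda_-\le2C\sqrt\eta.
  \end{equation*}
  The numbers $r,n,\gamma$ and $C$ do not depend on $d$ or $\eta$. For small $\eta$, this is a contradiction.
\end{proof}

\section{Further applications}
\label{sec:applications}

\subsection{Dilations and linear maps}

Applying Theorem \ref{thm:main} to $s\Phi$ and letting $s\uparrow1$, we see that \eqref{eqn:vN} holds for every finite
contractive column of multipliers.

\begin{proof}[Proof of Corollaries \ref{cor:dilation} and \ref{cor:linear}]
  By Arveson's dilation theorem \cite{Arveson72}, a commuting tuple that satisfies \eqref{eqn:vN} for all matrix
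  polynomials dilates to a tuple of commuting normal operators with joint spectrum in $\partial\bB_N$.
  Conversely, a compression of a spherical unitary is a column contraction. This proves Corollary \ref{cor:dilation}.
  Corollary \ref{cor:linear} follows by scaling and taking $P(x)=\sum_jx_jA_j$.
\end{proof}

Corollary \ref{cor:linear} can also be read as a statement about products. If $B:\bC^N\times\cE\to\cF$ is any
bounded bilinear map, then
\begin{equation*}
  \|B(\Phi,F)\|_{\cH\otimes\cF}\le\|B\|\,\|\Phi\|_{\Mult(\cH,\cH\otimes\bC^N)}\,\|F\|_{\cH\otimes\cE}.
\end{equation*}
The column-row property is the case of the dot product. Taking the exterior product instead shows that all maps in the
Koszul complex of a contractive column multiplier are contractions.

\subsection{Spaces with a complete Pick factor}

Hartz extended the column-matrix property to pairs of spaces. His argument also applies to Corollary \ref{cor:linear}.

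\begin{thm}
  Let $\cH_S$ and $\cH_K$ be reproducing kernel Hilbert spaces on $X$, where $S$ is a normalized complete Pick kernel and
  $K/S$ is a positive kernel. Let $\Phi$ be a contractive multiplier from $\cH_S$ to $\cH_K\otimes\bC^N$, and let
  $L:\bC^N\to B(\cE,\cF)$ be a linear contraction. Then $L\circ\Phi$ is a contractive multiplier from $\cH_S\otimes\cE$ to
  $\cH_K\otimes\cF$.
\end{thm}

\begin{proof}
  Write $(K/S)(x,y)=\Theta(x)\Theta(y)^*$ with $\Theta:X\to B(\cG,\bC)$. Then $\Theta$ is a contractive multiplier from
  $\cH_S\otimes\cG$ to $\cH_K$. As shown in \cite[Section 3.8]{Hartz23}, Leech's theorem gives a contractive multiplier $\Psi$
  from $\cH_S$ to $\cH_S\otimes\cG\otimes\bC^N$ with $\Phi=(\Theta\otimes I)\Psi$. The linear map
  \begin{equation*}
    \widetilde L:\cG\otimes\bC^N\to B(\cE,\cG\otimes\cF),\qquad\widetilde L(\xi\otimes x)v=\xi\otimes L(x)v,
  \end{equation*}
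  is a contraction, as one sees by expanding in an orthonormal basis of $\cG$. By Theorem \ref{thm:main},
  $\widetilde L\circ\Psi$ is a contractive multiplier of $\cH_S$. Finally,
  $L\circ\Phi=(\Theta\otimes I)(\widetilde L\circ\Psi)$.
\end{proof}

\section{Counterexamples and questions}
\label{sec:counter}

\subsection{Failure for rows}

In Theorem \ref{thm:main}, columns cannot be replaced by rows. The pair $(z_1,z_2)$ is a contractive row multiplier of
$H^2_2$, and $2x_1x_2$ is bounded by $1$ on $\bB_2$, but $\|2z_1z_2\|_{H^2_2}=\sqrt2$.

\subsection{Failure for powers of a complete Pick kernel}

Let $\cH_a$ be the space on $\bB_d$ with kernel $(1-\langle z,w\rangle)^{-a}$. For $0<a\le1$, it is a complete Pick space.
For $a\ge d$, the norm of a multiplier is its supremum norm. So the conclusion of Theorem \ref{thm:main} holds in both
ranges. Hartz \cite{Hartz23} asked whether $\cH_a$ has the column-row property for $1<a<d$. It does so with some finite
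constant \cite{AHMR21}, but the constant can be larger than $1$.

\begin{exa}
  Let $a=3$ and $d=7$, and put $q=z_1^2+\cdots+z_7^2$. The space $\cH_3$ is the orthogonal sum of the spaces
  $q^m\mathcal Y_l$ for $m,l\ge0$, where $\mathcal Y_l$ consists of the homogeneous polynomials of degree $l$ that are
  annihilated by $\sum_j\partial_j^2$. We have $\|z^\alpha\|^2=2\,\alpha!/(|\alpha|+2)!$, and
  $\sum_j\partial_j^2(q^{m+1}y)=4(m+1)(m+l+\frac72)\,q^my$ for $y\in\mathcal Y_l$. It follows that $M_q$ maps
  $q^m\mathcal Y_l$ onto $q^{m+1}\mathcal Y_l$ and multiplies squared norms by
  \begin{equation*}
    w_{m,l}=\frac{4(m+1)(m+l+\frac72)}{(2m+l+3)(2m+l+4)}.
  \end{equation*}
  This is decreasing in $l$. The numbers $w_m=w_{m,0}=1+\frac{2m+1}{(2m+3)(m+2)}$ are decreasing for $m\ge1$, and
  \begin{equation*}
    w_0=\tfrac76,\qquad w_1=\tfrac65,\qquad w_2=\tfrac{33}{28},\qquad w_3=\tfrac{52}{45}.
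  \end{equation*}
  The squared column norm of the pair $(q^3,q/2)$ is therefore
  \begin{equation*}
    \max\big(w_0w_1w_2+\tfrac14w_0,\ w_1w_2w_3+\tfrac14w_1\big)=\tfrac{33}{20}+\tfrac7{24}.
  \end{equation*}
  Applying the adjoint of the row to $q^3$ shows that the squared row norm is at least
  \begin{equation*}
    w_0w_1w_2+\tfrac14w_2=\tfrac{33}{20}+\tfrac{33}{112}>\tfrac{33}{20}+\tfrac7{24}.
  \end{equation*}
  Hence $\cH_3$ does not have the column-row property with constant $1$.
\end{exa}

\subsection{Questions}

The example does not determine the exact range of parameters.

\begin{quest}
  For which $d$ and which $a\in(1,d)$ does $\cH_a$ satisfy the conclusion of Theorem \ref{thm:main}? Is this equivalent to
  the column-row property with constant $1$ for these spaces?
\end{quest}

Our proof is by contradiction and gives no description of the dilation in Corollary \ref{cor:dilation}.

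\begin{quest}
  Can a spherical unitary dilation be constructed explicitly from a transfer function realization of a contractive
  column multiplier?
\end{quest}

\end{document}
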